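\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[section]{algorithm}
\usepackage{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SP}{\mathit{SP}}
\newcommand{\VP}{\mathcal{VP}}

\title{Approximation Algorithms for Vertex Guarding with a Ratio\\ Depending Only on the Number of Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the art gallery problem with vertex guards, one seeks a smallest set of vertices that together see a polygon $P$. Ghosh conjectured in 1987 that a constant approximation ratio is attainable when $P$ is simple. Bhattacharya, Ghosh and Pal announced a proof in 2017, but their treatment of the interior of $P$ was later found to be erroneous. The best established ratios are $O(\log\log\OPT)$ for simple polygons and $O(\log h\log\OPT)$ for polygons with $h$ holes. We prove three results.
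(i) A deterministic polynomial-time algorithm guards a simple polygon, including its interior, with $O(\OPT)$ vertex guards. The same holds for edge guards. This proves Ghosh's conjecture.
(ii) For polygons with $h$ holes, vertex guarding can be approximated within $O(\log(h+2))$ in deterministic polynomial time. This is optimal up to a constant factor unless $\mathrm{P}=\mathrm{NP}$.
(iii) Vertex guards in simple polygons admit $\varepsilon$-nets of size $O(\varepsilon^{-1}\alpha(\varepsilon^{-1}))$, where $\alpha$ is the inverse Ackermann function.
\end{abstract}

\section{Introduction}

\subsection{The art gallery problem with guards on the boundary}

A \emph{polygon with $h$ holes} is a compact connected region $P$ of the plane bounded by $h+1$ disjoint simple closed polygonal curves. It is \emph{simple} if $h=0$. Two points \emph{see} each other if the segment between them lies in $P$. A \emph{vertex guard} is a vertex of $P$. An \emph{edge guard} is an edge of $P$, and it sees whatever one of its points sees. The task is to see all of $P$, or a prescribed part of it, with few guards. We write $n$ for the number of vertices and $\OPT$ for the minimum number of guards.

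\subsection{Known hardness and approximation results}

Eidenbenz, Stamm and Widmayer \cite{ESW} proved that vertex guarding is APX-hard in simple polygons, and gave a logarithmic lower bound on the ratio when holes are allowed. Bhattacharya, Ghosh and Roy \cite{BGR} showed that, with holes, a ratio better than $((1-\varepsilon)/12)\ln n$ would imply $\mathrm{P}=\mathrm{NP}$.

In 1987, Ghosh \cite{Ghosh} obtained the ratio $O(\log n)$ for vertex and edge guards, and conjectured a constant ratio for simple polygons. Valtr's bounds on the VC-dimension of visibility \cite{Valtr} give the ratio $O(\log\OPT)$ for vertex guards in simple polygons, and $O(\log h\log\OPT)$ with $h$ holes; see \cite{King,KK}. In 2011, King and Kirkpatrick \cite{KK} constructed $\varepsilon$-nets of size $O(\varepsilon^{-1}\log\log\varepsilon^{-1})$ for simple polygons. These give the ratio $O(\log\log\OPT)$ for any finite set of candidate guards on the boundary that includes the vertices.

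In 2017, Bhattacharya, Ghosh and Pal \cite{BGP} stated the ratio 18 for guarding the vertices or the boundary of a simple polygon, and 27 for guarding the whole polygon. Ashur, Filtser and Katz \cite[Section~1]{AFK} report that the algorithm for the whole polygon is erroneous. It relies on the claim that certain unguarded regions always have a side on the boundary, and this claim has counterexamples. They describe the conjecture as unresolved, and prove it, with ratio $2+\varepsilon$, for polygons weakly visible from an edge. We know of no later resolution.

\subsection{Our contributions}

We give a deterministic $O(\log(h+2))$-approximation algorithm for vertex guarding a polygon with $h$ holes. Its running time is a polynomial whose degree does not depend on $h$. The set to be guarded may be the whole polygon, its boundary, or any finite set of points. For both vertex and edge guards we also find a solution of size $O(\OPT+h^6)$. Thus Ghosh's conjecture holds, and it remains true for every fixed number of holes. As a by-product, we replace the factor $\log\log\varepsilon^{-1}$ in the nets of \cite{KK} by $\alpha(\varepsilon^{-1})$.

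Our constant is not optimized and is in the thousands. In particular, we do not improve the number 18 stated in \cite{BGP} for the vertices and the boundary of a simple polygon, or the running times stated there. We use no result of that paper.

The algorithm solves the linear relaxation and cuts the boundary into fragments of small fractional weight. A few guards, placed where shortest paths separate, ensure that each unguarded point sees at most nine fragments. For points that see more than one fragment, we round the fractional solution with constant loss. All other points give independent subproblems, one for each fragment. After two rounds each subproblem has weight $O(\log\log n)$. There we enumerate the subsets of a small set of vertices, and complete each subset by rounding a second linear program.

Weighted fragments, guards at tangencies, and hierarchical fragmentation come from King and Kirkpatrick \cite{KK}. Lemma~\ref{fork} is a shortest-path version of their tangent lemma. The triples in Lemma~\ref{nine} follow the interval-chain constructions of Alon et al.\ \cite{AKNSS}. Assigning a point to a part of its view that carries constant weight is a standard device, used for terrains in \cite{EKMMS}. The layering in Lemma~\ref{round} is in the spirit of the link-distance partitions in \cite{Suri,BGP}. The main new steps are the constant-loss rounding of Lemma~\ref{round} and its combination with enumeration in Lemma~\ref{light}.

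\subsection{Organization of the paper}

Section~\ref{prelim} contains definitions and basic facts. Section~\ref{partition} introduces fragments. Sections~\ref{beyond} and~\ref{confined} give the two procedures for placing guards, and Section~\ref{hierarchy} combines them. Section~\ref{holes} treats holes. The main theorems appear in Section~\ref{final}, and open questions in Section~\ref{conclusion}.

\section{Preliminary definitions and notation}\label{prelim}

\subsection{Sites, targets and fractional covers}

We make no general position assumption, and allow vertices with angle $\pi$. An instance specifies a finite nonempty set of points called \emph{targets}, and a set of \emph{sites} at which guards may be placed. The sites are all the vertices and any subset of the edges, where edges are taken without their endpoints. A target sees a site if it sees one of its points.

This covers the problems of the introduction. To guard $P$ or its boundary, take a target in every relevant face, of every dimension, of the arrangement of lines through two vertices. Points of one face see the same vertices and the same closed edges, as in \cite{Ghosh}. For edge guards, make every edge a site. A closed edge is a union of three sites, and every site lies in a closed edge, so this loses a factor of at most three.

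A \emph{fractional cover} $x$ gives nonnegative weights to the sites so that every target sees total weight at least 1. Let $\tau$ be the minimum total weight of a fractional cover. It is found by linear programming, and $1\le\tau\le\OPT\le n$.

\subsection{Shortest paths and visibility in a disk}

To handle holes later, we allow a simple polygon to overlap itself. A \emph{disk} $D$ is obtained by gluing finitely many Euclidean triangles along whole sides in the pattern of a tree. All its vertices lie on its boundary. A triangulated simple polygon is a disk. Our other disks will consist of copies of triangles of $P$, and shortest paths in them can be computed in polynomial time \cite{HS}.

Orient the boundary. We write $[s,t]$ and $(s,t)$ for the closed and open boundary arcs from $s$ to $t$, and $<$ for the order along an arc. Two pairs of boundary points \emph{interlace} if they share a point or alternate around the boundary. A disk is a CAT(0) space \cite[Chapter~II.11]{BH}, so any two points $a,b$ are joined by a unique shortest path $\SP(a,b)$. A set is \emph{convex} if it contains the shortest path between any two of its points. We use four standard facts.

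\begin{description}
\item[(P1)] A polygonal path is shortest if and only if it turns only at vertices of $D$, and its angle at each vertex it passes through, measured within $D$, is at least $\pi$. We say that it \emph{bends} there if the angle exceeds $\pi$. The intersection of two shortest paths is connected.
\item[(P2)] If two pairs interlace, every path joining the first pair meets every path joining the second.
\item[(P3)] Let $[s,t]\subseteq[s',t']$, and let $c$ be a vertex outside $[s',t']$. If $\SP(s,t)$ bends at $c$, then so does $\SP(s',t')$. Indeed, the shortest paths from $c$ to $s',s,t,t'$ do not cross, so they leave $c$ in this angular order, and (P1) applies.
\item[(P4)] For each point $p$ and boundary point $y_0$, there is a boundary point $y$ with $p\in\SP(y_0,y)$. Take $y=p$ if $p$ is on the boundary, and otherwise prolong the last segment of $\SP(y_0,p)$.
\end{description}

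A point $p$ \emph{sees} $w$ if $\SP(p,w)$ has no bend. In a simple polygon this is the usual notion. Let $\VP(p)$ be the set of points seen by $p$. If $w$ is hidden from $p$, let $b(w)$ be the first bend of $\SP(p,w)$. The point $p$ will always be clear from the context.

\begin{lemma}\label{convex}
The set $\VP(p)$ is closed and convex. On each maximal boundary arc hidden from $p$, the function $b$ is constant, and its value is an endpoint of that arc.
\end{lemma}
\begin{proof}
Let $w$ be hidden and put $b=b(w)$. Measure angles at $b$ from the direction towards $p$, so that $\SP(b,w)$ leaves at an angle $\beta>\pi$. Draw a segment from $b$ at an angle strictly between $\pi$ and $\beta$, up to its first boundary point $c$. It splits $D$ into two closed parts, both convex by (P1). Each of $\SP(p,b)$ and $\SP(b,w)$ meets $bc$ only at $b$. Hence $p$ and $w$ lie in different components of $D\setminus bc$.

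Let $U$ be the component containing $w$. For $w'\in U$, the path $\SP(b,w')$ stays in the closure of $U$, so it leaves $b$ at an angle greater than $\pi$. By (P1), $w'$ is hidden and $b(w')=b$. Thus $D\setminus U$ is a closed convex set that contains $\VP(p)$ and omits $w$. This proves the first claim, and shows that $b$ is locally constant. If $w$ is on the boundary, then $U\cap\partial D$ is a hidden open arc that contains $w$ and has the visible endpoint $b$. The second claim follows.
\end{proof}

Let $t$ lie in the maximal hidden arc $(a,a')$. We call $t$ \emph{backward} if $b(t)=a$, and \emph{forward} if $b(t)=a'$. All points of one hidden arc have the same type.

An arc $[s,t]$ is \emph{narrow} for $p$ if $p\in\SP(y_0,y_1)$ for some boundary points $y_0,y_1\notin(s,t)$. Subarcs of narrow arcs are narrow.

For vertices $t,r,s$, let $f(t;r,s)$ be the last common point of $\SP(t,r)$ and $\SP(t,s)$. It is a vertex, by (P1). The two \emph{forks} of a triple $s<r<t$ are $f(t;r,s)$ and $f(s;r,t)$.

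\begin{lemma}\label{fork}
Let $s<r<t$ be vertices such that $[s,t]$ is narrow for $p$, and suppose that $p$ sees a point in each of $[s,r]$ and $[r,t]$. If $t$ is backward, then $b(t)\in\SP(r,t)$ and $p$ sees $f(t;r,s)$. If $s$ is forward, then $b(s)\in\SP(s,r)$ and $p$ sees $f(s;r,t)$.
\end{lemma}
\begin{proof}
By symmetry, suppose that $t$ is backward. Then $b=b(t)$ lies in $[r,t]$. Choose $y_0,y_1$ as in the definition of a narrow arc. By (P2), $\SP(s,t)$ meets $\SP(y_i,p)\cup\SP(p,b)$ for $i=0,1$. If it missed $\SP(p,b)$, it would meet $\SP(y_0,y_1)$ on both sides of $p$ without containing $p$, contrary to (P1). So it meets $\SP(p,b)$ at a point $w$. Now $\SP(w,t)$ is a subpath of $\SP(p,t)$ that contains $b$. Therefore $b\in\SP(s,t)$. The same argument gives $b\in\SP(r,t)$.

Suppose that $f=f(t;r,s)$ is hidden. Both paths from $t$ reach the visible point $b$ before $f$. By convexity, all their points after $f$ are hidden. Thus $\SP(s,f)\cup\SP(f,r)$ is a hidden path from $s$ to $r$. Let $z\in[s,r]$ be visible. By (P2), this hidden path meets $\SP(z,b)\subseteq\VP(p)$, a contradiction.
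\end{proof}

\section{Partitioning the boundary into fragments}\label{partition}

A \emph{vertex arc} is an arc $A=[u,v]$ whose ends are distinct vertices. A site is \emph{inside} $A$ if it lies in $(u,v)$. We write $x(A)$ for the total weight of the sites inside $A$.

Choose vertices $u=a_0<a_1<\dots<a_m=v$, called \emph{marks}. The $m$ closed arcs $[a_{i-1},a_i]$ are the \emph{fragments}. A point sees a fragment if it sees one of its points. The \emph{basic guards} are the marks together with the forks of $(u,r,t)$ and $(r,t,v)$ for every fragment $[r,t]$. Triples with a repeated vertex are always omitted. There are $O(m)$ basic guards.

We usually choose the marks by weight. To form the \emph{$\delta$-partition} of $A$, scan the sites inside $A$ in order and add up their weights. Whenever the sum reaches or exceeds $\delta$, select the current site and reset the sum to zero. The marks are $u$, $v$, the selected vertices, and the ends of the selected edges. Then $m\le 2x(A)/\delta+1$. We also count the $O(m)$ selected sites among the basic guards. Consequently, a point that sees no basic guard sees weight less than $\delta$ inside each fragment.

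Let $p$ see no mark, and list the fragments that it sees in boundary order. The \emph{span} of a consecutive part of this list is the smallest subarc of $A$ containing that part. The part is a \emph{forward run} if its span is narrow and all marks in its span are forward. A \emph{backward run} is defined likewise. Lemma~\ref{fork} gives the following property.

\begin{description}
\item[(R)] If $s<r<t$ are marks in the span of a run, and each of $[s,r]$ and $[r,t]$ contains a fragment of the run, then $p$ sees a fork of $(s,r,t)$.
\end{description}

\begin{lemma}\label{runs}
If $p$ sees no basic guard, the fragments that it sees can be divided into a forward run, a backward run, and at most five other fragments. Either run may be empty.
\end{lemma}
\begin{proof}
Apply (P4) with $y_0=u$. If $y\notin(u,v)$, then $A$ is narrow, and we replace $y$ by $v$. In either case $[u,y]$ and $[y,v]$ are narrow.

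Let $F_i=[r_i,t_i]$, $1\le i\le k$, be the fragments contained in $[u,y]$ that $p$ sees. For $i\ge2$ the mark $t_i$ is forward, since otherwise Lemma~\ref{fork} would make the basic guard $f(t_i;r_i,u)$ visible. For $i<k$, the arc $[t_i,r_{i+1}]$ is hidden, so all its marks have the type of $t_i$. Hence $F_3,\dots,F_k$ form a forward run.

Symmetrically, all but the last two fragments seen in $[y,v]$ form a backward run. At most one further fragment has $y$ in its interior.
\end{proof}

\begin{lemma}\label{nine}
One can add $O(m\log(m+1))$ vertices to the basic guards so that every point that remains unguarded sees at most nine fragments.
\end{lemma}
\begin{proof}
Split $A$ at its middle mark and recurse on both halves, down to single fragments. Whenever an arc is split at a mark $a$, add the forks of every triple formed by $a$ and the two ends of a fragment of that arc. This adds $O(m\log(m+1))$ vertices.

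Suppose that an unguarded point has a run of at least three fragments. Take the smallest arc of the recursion that contains the run, and let $a$ be its splitting mark. The run has fragments on both sides of $a$, and at least two on one side. Property (R) applies to $a$ and the two ends of the run's outermost fragment on that side. So the point sees an added guard, a contradiction. By Lemma~\ref{runs}, an unguarded point sees at most $2+2+5$ fragments.
\end{proof}

\section{Placement of guards for targets that see beyond an arc}\label{beyond}

We now round the weights inside an arc with constant loss, for targets that also see something outside it.

\subsection{Placement of guards for a free arc}

A vertex arc $B=[u,v]$ is \emph{free} if every bend of $\SP(u,v)$ lies in $B$.

\begin{lemma}\label{free}
Let $B$ be a free arc with any set of marks. If $p$ sees a boundary point outside $B$ and sees no basic guard, then it sees at most three fragments of $B$.
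\end{lemma}
\begin{proof}
Suppose otherwise, and let $[r_i,t_i]$, $1\le i\le4$, be the first four fragments seen by $p$.

\emph{Case 1: $B$ is narrow.} The marks $t_2$ and $r_3$ lie in the same hidden arc. By Lemma~\ref{fork}, $p$ sees $f(t_2;r_2,u)$ if they are backward, and $f(r_3;t_3,v)$ if they are forward. Both forks are basic guards, a contradiction.

\emph{Case 2: $B$ is not narrow.} By (P4), choose a boundary point $y$ with $p\in\SP(v,y)$. Since $B$ is not narrow, $y\in(u,v)$. Suppose that $v$ is forward. Then $c=b(v)$ is the first visible point after $v$, and it lies outside $B$ by hypothesis. The path $\SP(y,v)$ contains $\SP(p,v)$, so it bends at $c$. By (P3), so does $\SP(u,v)$, which is impossible because $B$ is free. Hence $v$ is backward. By symmetry, $u$ is forward.

Both $[u,y]$ and $[y,v]$ are narrow. If $t_2\le y$, then $p$ sees $f(u;r_2,t_2)$ by Lemma~\ref{fork}. Otherwise $y<r_3$, and $p$ sees $f(v;t_3,r_3)$. Again both forks are basic guards.
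\end{proof}

\subsection{Placement of guards for a general arc}

For a general arc we divide the targets into classes. Each class is handled by two free arcs, and each site contributes its weight to at most seven classes.

\begin{lemma}\label{round}
Let $A=[u,v]$ be a vertex arc and let $x$ be any nonnegative weights. Suppose that every target in a set $T$ sees weight at least 1 inside $A$, and also sees a site that is not inside $A$. Then $T$ can be guarded with $O(x(A))$ sites in polynomial time.
\end{lemma}
\begin{proof}
For each $p\in T$ and each site $g$ that it sees, choose a visible point $z(p,g)\in g$. Call these the \emph{sight points} of $p$. For a sight point $z$ of an interior target $p$, let $z^*$ be the first boundary point on the ray from $p$ directed away from $z$. If $p$ is on the boundary, put $z^*=p$. Let $Z$ consist of all vertices, all sight points, and all the points $z^*$.

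A \emph{chord} is a pair of distinct points of $Z$ that see each other. Let $H$ be the graph on the chords in which interlacing chords are adjacent. A walk in $H$ \emph{joins} $a$ to $a'$ if its first chord contains $a$ and its last contains $a'$. We need two observations.

(a) If a walk joins $a$ to $a'$, then every pair $\{z,z'\}$ of distinct points that interlaces $\{a,a'\}$ interlaces a chord of the walk. Otherwise each chord has both its points in one of the two open arcs determined by $z,z'$. Consecutive chords must use the same arc, so $a$ and $a'$ lie in the same open arc, a contradiction.

(b) Any two distinct sight points $z,z'$ of a target $p$ are joined by a walk with at most two chords. If $p$ is on the boundary, use $\{z,p\}$ and $\{p,z'\}$, omitting a pair whose points coincide. Let $p$ be interior. If $z,z'$ lie in opposite directions from $p$, then $\{z,z'\}$ is a chord. Otherwise use $\{z,z^*\}$ and $\{z',z'^*\}$. These share a point if the directions are equal. If not, their segments cross at $p$ and have no other common point, so their ends alternate.

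\emph{The classes.} Let $\sigma_1,\dots,\sigma_\ell$ be a shortest walk joining $u$ to $v$. Such a walk exists because the edges of $D$ give chords. Each $p\in T$ has sight points $z\in(u,v)$ and $z'\notin(u,v)$. By (a), $\{z,z'\}$ interlaces some $\sigma_i$. Put $p$ in the class $T_i$ for one such $i$. Let $x_i$ equal $x$ on the sites inside $A$ that are seen by a member of $T_i$, and zero on all other sites. Let $X_i$ be its total weight.

Suppose that $p\in T_i$ sees $g$. The sight points of $p$ do not all lie in one open arc determined by $\sigma_i$. So $\sigma_i$ interlaces a pair consisting of $z(p,g)$ and another sight point of $p$. By (a) and (b), some chord containing $z(p,g)$ is within distance 2 of $\sigma_i$ in $H$. Any two chords that each contain a point of $g$ are within distance 2, since the points of a site see each other. Thus, if $g$ is also seen from $T_j$, the distance from $\sigma_i$ to $\sigma_j$ is at most 6. As the walk is shortest, $|i-j|\le6$. Therefore
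\[
\sum_i X_i\le 7x(A).
\]

\emph{Guarding a class.} Let $T_i$ be nonempty, so that $X_i\ge1$, and write $\sigma_i=\{a,a'\}$. For each of $[a,a']$ and $[a',a]$ that contains a vertex, let $B$ be its subarc from the first vertex to the last. If $B$ is a single vertex, place a guard there. Otherwise $B$ is free: a bend at a vertex outside $B$ would, by (P3), also be a bend of $\SP(a,a')$. In this case place the basic guards of the $\frac16$-partition of $B$ with respect to $x_i$. Finally, place guards at the at most two edge sites containing $a$ or $a'$. We have used $O(X_i)$ guards, and every site is now a guard or is inside a fragment of one of the arcs $B$.

Suppose that $p\in T_i$ is still unguarded. It sees a point in each of $[a,a']$ and $[a',a]$, and it sees no endpoint of either arc $B$. Hence, for each arc $B$, it sees a boundary point outside $B$. By Lemma~\ref{free}, it sees at most six fragments in all. It then sees $x_i$-weight less than 1, a contradiction. Summing over the nonempty classes proves the lemma.
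\end{proof}

\section{Placement of guards for targets confined to a light arc}\label{confined}

A target is \emph{confined} to an arc if all the sites that it sees are inside that arc. For these targets we compare with an optimal integral solution. We first show that most of the work of a guard can be done by four vertices from a small set.

Fix marks on a vertex arc, and let $N$ be the set of forks of all triples of marks. Let $p$ see no basic guard, and fix its runs as in Lemma~\ref{runs}. A fragment is \emph{regular} for $p$ if it belongs to the forward run and is not its last member, or belongs to the backward run and is not its first member. The other fragments seen by $p$ are \emph{exceptional} for $p$. There are at most seven of them.

\begin{lemma}\label{substitute}
For each site $g$ inside a fragment $F$, there is a set $N(g)\subseteq N$ of at most four vertices with the following property. If $p$ sees $g$ but no basic guard, and $F$ is regular for $p$, then $p$ sees a member of $N(g)$.
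\end{lemma}
\begin{proof}
Write $F=[r,t]$, and consider the vertices of $F$ that lie on $\SP(r,t)$. In boundary order, let $w$ be the last of them that is not after $g$, and let $w'$ be the first that is not before $g$. Starting from each of $w,w'$, walk along $\SP(r,t)$ in both directions, and take the first member of $N$ encountered, if any. The starting vertex counts. The vertices taken form $N(g)$.

Suppose that $F$ is in the forward run of $p$. The other case is symmetric and uses $w'$. Let $t'$ be the end of the span of the run. Apply Lemma~\ref{fork} to $r<t<t'$. It shows that $b=b(r)$ lies on $\SP(r,t)$, and that $p$ sees the vertex $f=f(r;t,t')\in N$, which also lies on $\SP(r,t)$.

Let $z\in g$ be visible from $p$. The vertex $b$ is the first visible point of $F$, so $r\le b\le w\le z\le t$. By (P2), $\SP(r,w)$ meets $\SP(b,t)$. Both are subpaths of $\SP(r,t)$, so $b\in\SP(r,w)$. Also by (P2), the visible path $\SP(b,z)$ meets $\SP(w,t)$. Thus each of $\SP(r,w)$ and $\SP(w,t)$ contains a visible point. By convexity $p$ sees $w$, and hence all of $\SP(w,f)$. This path contains a member of $N(g)$.
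\end{proof}

\begin{lemma}\label{light}
Let $x$ be a fractional cover, and let $T$ be a nonempty set of targets confined to a vertex arc $A$. Let $k$ be the minimum number of sites that guard $T$. One can guard $T$ with $O(x(A)+k)$ sites, in time $2^{O(x(A)^3)}$ times a polynomial.
\end{lemma}
\begin{proof}
We have $x(A)\ge1$. Place the $O(x(A))$ basic guards of the 1-partition of $A$, and let $T'$ be the set of targets of $T$ that remain unguarded. Each sees $x$-weight less than 1 inside any single fragment, and therefore sees sites inside at least two fragments.

The set $N$ has $O(x(A)^3)$ members. For every $Y\subseteq N$, solve the following linear program: minimize the total of nonnegative site weights $y$, subject to each target of $T'$ not guarded by $Y$ seeing $y$-weight at least 1 inside its exceptional fragments.

Suppose that the program is feasible, with optimal solution $y$ of value $\lambda_Y$. Assign each of its targets to a fragment inside which that target sees $y$-weight at least $1/7$. Apply Lemma~\ref{round}, with weights $7y$, to each fragment and its assigned targets. Together with $Y$, this guards $T'$ with $|Y|+O(\lambda_Y)$ sites. Keep the smallest solution over all $Y$.

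To bound its size, let $G$ be a set of $k$ sites guarding $T$. Let $Y$ be the union of the sets $N(g)$ over the sites $g\in G$ that are inside fragments. Then $|Y|\le4k$. Every $p\in T'$ sees some $g\in G$, and $g$ is inside a fragment because $p$ is confined to $A$ and sees no mark. If $Y$ does not guard $p$, that fragment is exceptional for $p$, by Lemma~\ref{substitute}. So giving weight 1 to the members of $G$ is feasible for this $Y$, and $\lambda_Y\le k$.
\end{proof}

\section{Traversing the hierarchy of fragments}\label{hierarchy}

It remains to make the arcs light enough for Lemma~\ref{light} to run in polynomial time.

\begin{lemma}\label{shrink}
Let $x$ be a fractional cover, and let $T$ be a nonempty set of targets confined to a vertex arc $A$. Put $\delta=\lceil\log_2(x(A)+1)\rceil$. In polynomial time one can place $O(x(A))$ guards so that each unguarded target of $T$ is confined to a fragment $F$ of the $\delta$-partition with $x(F)<\delta$.
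\end{lemma}
\begin{proof}
Place the basic guards and the guards of Lemma~\ref{nine}. Since $x(A)\ge1$ and $m\le2x(A)/\delta+1$, their number is $O(x(A))$. Each remaining target sees only unselected sites, and these are inside at most nine fragments.

If they are all inside one fragment $F$, then $F$ is not a selected edge. Hence $x(F)<\delta$, as required. Assign every other remaining target to a fragment inside which it sees weight at least $1/9$. Apply Lemma~\ref{round}, with weights $9x$, to each fragment and its assigned targets. This uses $\sum_F O(x(F))=O(x(A))$ guards.
\end{proof}

\begin{algorithm}[H]
\caption{Computing a guard set $S$ for the targets in a disk}\label{main}
\begin{algorithmic}[1]
\State Compute an optimal fractional cover $x$
\State Choose an edge $[v,u]$, and let $S$ be the set of sites contained in it
\State $\mathcal A\gets\{[u,v]\}$
\For{two rounds}
\State Discard the arcs of $\mathcal A$ to which no unguarded target is confined
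\State Apply Lemma~\ref{shrink} to each arc and its unguarded targets, adding the guards to $S$
\State Replace each arc by its fragments of weight less than the value $\delta$ used for it
\EndFor
\State Apply Lemma~\ref{light} to each arc that has unguarded targets, adding the guards to $S$
\State \Return $S$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{disk}
Algorithm~\ref{main} runs in polynomial time and guards all targets in a disk with $O(\OPT)$ sites.
\end{theorem}
\begin{proof}
After line 3, each unguarded target is confined to an arc of $\mathcal A$. Lemma~\ref{shrink} preserves this property, so the output guards every target.

At each stage the arcs of $\mathcal A$ have disjoint interiors. Each round therefore adds $O(\tau)$ guards. Let $G$ be an optimal solution, and let $k_A$ be the number of its sites inside $A$. These sites guard all targets confined to $A$. The last stage thus adds $\sum_A O(x(A)+k_A)=O(\tau+\OPT)$ guards. The total is $O(\OPT)$.

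Since $\tau\le n$, the arcs have weight $O(\log n)$ after one round and $O(\log\log n)$ after two. The exponential factor in Lemma~\ref{light} is then $2^{O((\log\log n)^3)}=n^{o(1)}$.
\end{proof}

\section{Algorithms for polygons with holes}\label{holes}

Let $P$ have $h\ge1$ holes. Triangulate it using its vertices, and choose a spanning tree of the dual graph. Exactly $h$ diagonals do not correspond to tree edges. Call them \emph{cuts}. We give one algorithm for large $\tau$ and another for small $\tau$.

\subsection{Placement of guards when the optimum is large}

Gluing the triangles along the spanning tree gives a disk $P_0$. Its boundary consists of $2h$ copies of cuts and at most $2h$ vertex arcs made of edges of $P$. The universal cover of $P$ consists of copies of $P_0$, called \emph{sheets}, glued along lifted cuts in the pattern of an infinite tree; see \cite{HS} for its algorithmic use.

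Every finite subtree of sheets is a disk. Its sites are the lifts of the sites of $P$, and they inherit their weights. Straight paths in the cover project to segments in $P$, and segments in $P$ lift to straight paths. Regard $P_0$ as one sheet, and fix a lift $\tilde p\in P_0$ of every target $p$.

\begin{lemma}\label{sheets}
One can compute in polynomial time a disk $D\supseteq P_0$ of $O(h^4)$ sheets such that, whenever a target $p$ sees a site $g$ in $P$, the point $\tilde p$ sees a lift of $g$ in $D$.
\end{lemma}
\begin{proof}
For each such pair $p,g$, lift one segment of visibility, starting at $\tilde p$. Let $D$ consist of the sheets met by these lifts. A path from $P_0$ to another sheet meets every lifted cut on the tree path to that sheet, so the sheets of $D$ form a subtree.

For a sheet of $D$ other than $P_0$, let $\tilde e$ and $\tilde f$ be the first and last lifted cuts on this tree path. They are joined by a straight path, possibly of length zero, and $\tilde f$ determines the sheet. Let $e,f$ be their projections. There are $2h$ choices of $\tilde e$ and $h$ choices of $f$. It suffices to show that each choice allows $O(h^2)$ lifts $\tilde f$.

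Choose a point $o_i$ in the interior of each hole. The plane segments $aa'$ with $a\in e$ and $a'\in f$ are parametrized by a square. The orientation of $(a,a',o_i)$ is the sign of a polynomial of degree at most two in the parameters. These $h$ polynomials divide the square into $O(h^2)$ connected cells, of all dimensions, on which their signs are constant. Neither $a$ nor $a'$ ever equals $o_i$. Hence, if one segment of a cell avoids all the $o_i$, then every segment of that cell does.

Two segments contained in $P$ that belong to the same cell are therefore homotopic in $\mathbb R^2\setminus\{o_1,\dots,o_h\}$, with their ends sliding along $e$ and $f$. This punctured plane retracts onto $P$, so such a homotopy also exists in $P$. Their lifts starting on $\tilde e$ thus end on the same lift of $f$.
\end{proof}

\begin{lemma}\label{large}
All targets in $P$ can be guarded with $O(\OPT+h^6)$ sites in polynomial time.
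\end{lemma}
\begin{proof}
Let $x$ be an optimal fractional cover in $P$, and let $K=O(h^4)$ be the number of sheets of $D$. Put $\delta=K\lceil\log_2(\tau+1)\rceil$. Take the $\delta$-partition of each of the at most $2h$ arcs of $\partial P_0$ described above, and place guards at the selected sites. Call the resulting fragments \emph{blocks}. A site of $P$ is inside at most one block.

The boundary of $D$ consists of lifted blocks and lifted cuts. Their number is
\[
m\le K(2\tau/\delta+4h)=O\bigl(\tau/\log(\tau+1)+h^5\bigr).
\]
Mark their endpoints. Delete the interior of one lifted cut from $\partial D$, which removes no site, and apply Lemma~\ref{nine} to the remaining arc. Project all its guards, including the basic ones, to $P$. So far we have used $O(\tau+m\log m)=O(\tau+h^6)$ guards.

Let $p$ be a target that remains unguarded. The sites seen by $\tilde p$ are inside at most nine lifted blocks. By Lemma~\ref{sheets}, $\tilde p$ sees weight at least $1/9$ inside one of them. Assign $p$ to the corresponding block $B$, and let $\gamma_p$ be the deck transformation that carries this lifted block to $B\subset\partial P_0$.

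Fix a block $B$ to which targets are assigned, and let $D_B$ be the union of the disks $\gamma_pD$ over these targets. Each of them contains $P_0$, so $D_B$ is a disk of polynomial size. Regard the points $\gamma_p\tilde p$ as targets in $D_B$. Each sees weight at least $1/9$ inside $B$. Those that also see a site not inside $B$ are guarded with $O(x(B))$ sites by Lemma~\ref{round}, applied with weights $9x$.

Every other point $\gamma_p\tilde p$ is confined to $B$. It sees a lift of each site that $p$ sees in $P$, and all these lifts are inside $B$. Fix an optimal solution in $P$, and let $k_B$ be the number of its sites inside $B$. Their copies in $P_0$ guard all these confined points. By Theorem~\ref{disk}, we can guard them with $O(k_B)$ sites of $D_B$.

Project all the guards to $P$. The bound follows from $\sum_B(x(B)+k_B)\le\tau+\OPT$.
\end{proof}

\subsection{Placement of guards when the optimum is small}

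In this subsection the only sites are the vertices. Counting visibility patterns directly saves a logarithmic factor over using their VC-dimension.

\begin{lemma}\label{patterns}
For any set $Y$ of $m\ge1$ vertices, the number of distinct sets $\VP(p)\cap Y$, over all $p\in P$, is $(m+h)^{O(1)}$.
\end{lemma}
\begin{proof}
Choose a triangle incident to each vertex of $Y$, and both triangles incident to each cut. Add the branching nodes of the smallest subtree of the spanning tree that connects the chosen triangles. Call these $O(m+h)$ triangles \emph{special}. Each component left by deleting them from the tree is adjacent to at most two special triangles.

A \emph{region} is a special triangle or one of these components, viewed as a disk. The \emph{doors} of a special triangle are its sides. The doors of a component are the diagonals that it shares with special triangles. There are $O(m+h)$ regions, each with at most three doors. Assign each point of $P$ to a region containing it, using a special triangle whenever possible.

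Let $p$ be assigned to the region $C$. For each door $e$ of $C$, the points of $e$ that $p$ sees within $C$ form a segment $e_p$, possibly empty, by Lemma~\ref{convex}. Every $g\in Y$ is a corner of a special triangle. So a segment in $P$ from $p$ to $g$ has an initial part in $C$ that ends on a door. It follows that $p$ sees $g$ if and only if the plane segment $pg$ contains a point of $e_p\cap\VP(g)$ for some door $e$ of $C$.

The set $e\cap\VP(g)$ has at most $h+1$ components. This is clear if $g$ is collinear with $e$. Otherwise choose a point in each component. Consecutive chosen points form with $g$ a triangle whose boundary lies in $P$ but whose interior does not. These triangles have disjoint interiors, and each contains a hole.

Describe $p$ and the segments $e_p$ by at most eight real parameters. For fixed $g$, $e$ and component $J$ of $e\cap\VP(g)$, whether $pg$ meets $e_p\cap J$ is decided by the signs of $O(1)$ polynomials of bounded degree in these parameters. Thus, within one region, $\VP(p)\cap Y$ is determined by the signs of $O(mh)$ such polynomials. They have $O((mh)^8)$ sign patterns \cite{BPR}. Summing over the regions proves the lemma.
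\end{proof}

\begin{lemma}\label{small}
All targets in $P$ can be guarded with $O(\tau\log(\tau+h))$ vertices in deterministic polynomial time.
\end{lemma}
\begin{proof}
We use the standard halving method \cite{Chazelle}. Let $m$ be a power of two with $2n\tau\le m<4n\tau$, and let $x$ be an optimal fractional cover. Take $\lfloor mx_g/\tau\rfloor$ copies of each vertex $g$, and add arbitrary vertices to obtain a multiset of size $m$. Every target sees at least $m/\tau-n$ members, which is a fraction of at least $1/(2\tau)$.

Put $m_0=c(\tau+h)^3$ for a large constant $c$. While $m>m_0$, pair the members and keep one from each pair, thereby halving $m$. Consider independent random choices. By Hoeffding's inequality and a union bound over the patterns of Lemma~\ref{patterns}, with positive probability the fraction seen by every target changes by $O(\sqrt{\log(m+h)/m})$. The method of conditional expectations finds such choices deterministically. Over all rounds, the changes sum to $O(\sqrt{(\log m_0)/m_0})$. This is at most $1/(4\tau)$ when $c$ is large.

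The targets have $(\tau+h)^{O(1)}$ distinct patterns on the final multiset, and each pattern contains a fraction of at least $1/(4\tau)$ of it. By averaging, some vertex belongs to a fraction of at least $1/(4\tau)$ of the patterns not yet hit. Choosing such vertices repeatedly hits all patterns in $O(\tau\log(\tau+h))$ steps.
\end{proof}

\section{Final results}\label{final}

In the next two theorems, the set to be guarded may be the whole polygon, its boundary, or a given finite set of points. The optimum is taken for the same set and the same kind of guards.

\begin{theorem}\label{simple}
For simple polygons, there are deterministic polynomial-time constant-factor approximation algorithms for guarding with vertex guards and with edge guards.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{disk} to the sites and targets described in Section~\ref{prelim}.
\end{proof}

\begin{theorem}\label{general}
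For polygons with $h$ holes, there is a deterministic polynomial-time algorithm for guarding with vertex guards whose approximation ratio is $O(\log(h+2))$. For both vertex and edge guards, a solution of size $O(\OPT+h^6)$ can be computed in deterministic polynomial time.
\end{theorem}
\begin{proof}
The case $h=0$ is Theorem~\ref{simple}. For $h\ge1$, the second claim follows from Lemma~\ref{large}. For the first, use Lemma~\ref{large} if $\tau\ge h^6$, and Lemma~\ref{small} otherwise.
\end{proof}

Since $h<n$, the lower bound of \cite{BGR} excludes a ratio of $o(\log h)$ unless $\mathrm{P}=\mathrm{NP}$.

The bounds for vertex guards also hold for any finite set of candidates on the boundary that includes the vertices, as in \cite{KK}: declare the candidates to be vertices. If the target set is finite, they hold even when guards may stand anywhere on the boundary. Such a guard can be moved, without losing a target, to a vertex or to an endpoint of a maximal boundary interval seen by a target.

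For the last result we use a theorem of Alon et al.\ \cite{AKNSS}. A \emph{$k$-chain} is a sequence of $k$ consecutive, disjoint, nonempty intervals of integers. A triple \emph{stabs} it if its members lie in three different intervals. Their theorem implies that, for $k\ge2\alpha(M)+6$, some family of $O(M)$ triples stabs every $k$-chain in $\{1,\dots,M\}$. The implied constant is absolute.

\begin{theorem}\label{nets}
Give the sites of a simple polygon nonnegative weights of total 1, and let $0<\varepsilon\le1$. Some set of $O(\varepsilon^{-1}\alpha(\varepsilon^{-1}))$ sites guards every point that sees weight at least $\varepsilon$. In particular, $\OPT=O(\tau\alpha(\tau))$.
\end{theorem}
\begin{proof}
We may assume that $q=\lceil1/\varepsilon\rceil$ exceeds a large constant. Put $k=2\alpha(q^2)+6=O(\alpha(q))$ and $\delta=\varepsilon/(2k+1)$. Place guards at the sites of one closed edge, and take the $\delta$-partition of the rest of the boundary. It has $M=O(kq)$ marks, so $M\le q^2$. Place its basic guards, and the forks of a family of $O(M)$ triples that stabs all $k$-chains of marks.

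Any $k-1$ consecutive fragments of a run divide the marks in their span into a $k$-chain. Property (R) applies to a triple that stabs this chain. Hence each run of an unguarded point has at most $k-2$ fragments. By Lemma~\ref{runs}, such a point sees at most $2k+1$ fragments, and so sees weight less than $\varepsilon$. For the last claim, divide an optimal fractional cover by $\tau$ and take $\varepsilon=1/\tau$.
\end{proof}

\section{Concluding remarks}\label{conclusion}

Assuming $\mathrm{P}\ne\mathrm{NP}$, the best approximation ratio for vertex guarding, as a function of the number of holes, is now determined up to a constant factor. Obtaining a small constant for simple polygons remains open. Lemma~\ref{light} compares with an integral optimum, so our proof does not decide whether $\OPT=O(\tau)$; Theorem~\ref{nets} leaves a factor of $\alpha(\tau)$. We also leave open the ratio $O(\log(h+2))$ for edge guards, which would follow from an analogue of Lemma~\ref{patterns}, and a constant ratio for guarding a whole simple polygon from unrestricted boundary points.

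\end{document}
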